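\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
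\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Normal crossing compactifications of character varieties]{Normal crossing log Calabi--Yau compactifications of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $GL(r,\CC)$ and $SL(r,\CC)$ character varieties of punctured surfaces with generic semisimple local monodromies are complements of simple normal crossing anticanonical divisors in smooth projective varieties, provided that the multiplicities of the eigenvalues have no common factor. The Goldman form extends to a nondegenerate logarithmic form. This covers generic regular semisimple monodromies in every rank and genus. For $GL(r,\CC)$ in positive genus, we show that the condition on the multiplicities is also necessary, unless the character variety is $(\CC^\star)^2$. In particular, the twisted $GL(r,\CC)$ character varieties of compact surfaces of genus $g\geq 2$ have no such compactification for $r\geq 2$.
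\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Character varieties of surfaces are the Betti moduli spaces of non-abelian Hodge theory. They are affine and symplectic, and their geometry at infinity is the subject of the geometric $P=W$ conjecture \cite{KNPS, MMS, Simpson}.

They have long been expected to admit log Calabi--Yau compactifications. Arg\"uz--Bousseau \cite{AB} constructed log canonical ones for $SL(2,\CC)$, and Su \cite{Su} did so for all connected reductive groups and generic local monodromies. When the character variety is smooth, the Minimal Model Program improves the singularities to divisorial log terminal (dlt). In this paper, we ask whether the singularities can be removed altogether. For $GL(r,\CC)$ and $SL(r,\CC)$, we show that they can when the multiplicities of the eigenvalues are coprime. For $GL(r,\CC)$ in positive genus, we answer the question completely.

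We fix notation in \S\ref{sec_intro_char}, formulate the question in \S\ref{sec_intro_snc}, and state the results in \S\ref{sec_intro_main}.

\subsection{Character varieties of punctured surfaces}
\label{sec_intro_char}

Let $\bS_{g,n}$ be the complement of $n\geq 1$ points in the compact oriented surface $\bS_g$ of genus $g\geq 0$. Let $G$ be $GL(r,\CC)$ or $SL(r,\CC)$, and let $\bC=(C_1,\dots,C_n)$ be semisimple conjugacy classes in $G$. The corresponding \emph{character variety} is
\[
\Ch_{g,n}^{G,\bC}:=\Big\{(A_j,B_j,M_i)\in G^{2g}\times\prod_{i=1}^n C_i \ \Big|\ \prod_{j=1}^g[A_j,B_j]\prod_{i=1}^n M_i=1\Big\}\ /\!/\, G\,.
\]
Following \cite[Definition 2.1.1]{HLRV}, we call $\bC$ \emph{generic} if $\prod_i\det C_i=1$ and if, for $0<k<r$, no product formed from $k$ eigenvalues of each $C_i$, counted with multiplicity, equals $1$. All the representations are then irreducible. The character variety is smooth and carries the Goldman symplectic form $\omega$ \cite{Goldman, GHJW}. Write $m_{i,\lambda}$ for the multiplicity of $\lambda$ as an eigenvalue of $C_i$. For $G=GL(r,\CC)$, the character variety is empty or has pure dimension
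\begin{equation}\label{eq_dim}
N=2+(2g-2+n)r^2-\sum_{i,\lambda}m_{i,\lambda}^2
\end{equation}
by \cite[Theorem 2.1.5]{HLRV}. Our results depend on the integer
\[
d:=\gcd_{i,\lambda}\,(m_{i,\lambda})\,,
\]
which divides $r$.

Two cases are of particular interest. If every $C_i$ has distinct eigenvalues, then $d=1$, and $\Ch_{g,n}^{G,\bC}$ is a relative character variety in the sense of \cite{AB}. If $n=1$ and $C_1$ is the scalar matrix given by a primitive $r$-th root of unity, then $d=r$, and $\Ch_{g,1}^{G,\bC}$ is the \emph{twisted character variety} of $\bS_g$ \cite{HRV}.

\subsection{Normal crossing log Calabi--Yau compactifications}
\label{sec_intro_snc}

An \emph{snc log Calabi--Yau compactification} of a smooth variety $X$ is a smooth projective variety $Y$ with a reduced simple normal crossing divisor $D$, such that $X=Y\setminus D$ and $K_Y+D\sim 0$. If $X$ is disconnected, we ask for such a pair for each component.

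\begin{question}\label{question}
For which generic $\bC$ does $\Ch_{g,n}^{G,\bC}$ admit an snc log Calabi--Yau compactification?
\end{question}

Each of these varieties has a dlt log Calabi--Yau compactification, by \cite[Theorem A]{Su} and \cite[Lemma 3.9]{AB}. This does not answer the question: resolving a dlt pair generally creates boundary divisors along which the volume form has no pole. The classical positive examples are the $SL(2,\CC)$ character varieties for $(g,n)=(0,4)$ and $(1,1)$, which are complements of triangles of lines in cubic surfaces.

\subsection{Main results}
\label{sec_intro_main}

Our first result, proved as Theorem \ref{thm_main_A}, is an existence theorem in arbitrary rank and genus.

\begin{mainthm}\label{thm_A}
Let $G$ be $GL(r,\CC)$ or $SL(r,\CC)$, let $g\geq 0$, and let $\bC$ be generic with $d=1$. Then every connected component of $\Ch_{g,n}^{G,\bC}$ has an snc log Calabi--Yau compactification $(Y,D)$. Moreover, $\omega$ extends to an everywhere nondegenerate section of $\Omega^2_Y(\log D)$.
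\end{mainthm}

For $G=SL(2,\CC)$ and Kostov generic traces different from $\pm2$, this replaces ``dlt'' by ``smooth with simple normal crossing boundary'' in \cite[Theorem A(ii)]{AB}. Some restriction on the traces is needed. For instance, the trace $-2$ is Kostov generic for $(g,n)=(1,1)$, but the relative character variety is then a singular cubic.

Our second result, proved as Theorem \ref{thm_main_B}, shows that the hypothesis $d=1$ is sharp.

\begin{mainthm}\label{thm_B}
Let $g\geq 1$ and let $\bC$ be generic. Then $\Ch_{g,n}^{GL(r,\CC),\bC}$ has an snc log Calabi--Yau compactification if and only if one of the following holds:
\begin{itemize}
\item[(i)] $d=1$, or
\item[(ii)] $g=1$ and all the classes $C_i$ are scalar, in which case the variety is $(\CC^\star)^2$.
\end{itemize}
In particular, the twisted $GL(r,\CC)$ character variety of $\bS_g$ has none when $g\geq2$ and $r\geq 2$.
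\end{mainthm}

Theorem \ref{thm_A} is an application of a general criterion, restated as Theorem \ref{thm_main_C}. If $O$ is a discrete valuation ring, we call an $O$-lattice $\Lambda$ in a symplectic vector space \emph{self-dual} if $\Lambda=\{\xi\mid\omega(\xi,\Lambda)\subset O\}$.

\begin{mainthm}\label{thm_C}
Let $Z$ be an integral projective variety, and let $B_1,\dots,B_s$ be effective Cartier divisors on $Z$ whose complement $X$ is smooth and carries a symplectic form $\omega$. For a divisorial valuation $v$ of $\CC(X)$, with valuation ring $O_v$ and center $p\in Z\setminus X$, set
\[
\Theta_v:=\{\partial\in\Der_\CC(\CC(X))\mid \partial(\cO_{Z,p})\subset O_v \text{ and } \partial f_j\in f_jO_v \text{ for all } j\}\,,
\]
where $f_j$ is a local equation of $B_j$ at $p$. If every $\Theta_v$ is self-dual, then $X$ has an snc log Calabi--Yau compactification on which $\omega$ is a nondegenerate logarithmic form. It is obtained from $Z$ by normalization and functorial log resolution.
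\end{mainthm}

To apply Theorem \ref{thm_C}, we embed the character variety in a projective moduli space of quiver representations, take the closure, and blow up explicit determinantal ideals. A valuation then determines an equivariant simplicial map from the universal cover of the surface to the Bruhat--Tits building of $PGL(r)$. We identify $\Theta_v$ with the lattice of first order deformations along which this map persists. That lattice is self-dual by Poincar\'e duality. The Minimal Model Program is not used.

The obstruction in Theorem \ref{thm_B} is the Brauer class of the universal projective local system. We exhibit a formal arc along which its residue has order $d$. From an snc log Calabi--Yau compactification, we would obtain a divisor along which the residue has order $d$ and the volume form has a pole. An Euler characteristic computation excludes such a divisor when $d>1$ and $N>2$.

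\subsection{Outline of the paper}

In \S\ref{sec_lattices}, we construct self-dual lattices in the tangent spaces of character varieties over valued fields. In \S\ref{sec_compact}, we construct the compactifications and deduce Theorem \ref{thm_A} from Theorem \ref{thm_C}. We prove Theorem \ref{thm_B} in \S\ref{sec_obstruction} and Theorem \ref{thm_C} in \S\ref{sec_criterion}.

\subsection{Related works and future directions}

\subsubsection{Compactifications of character varieties}
Log Calabi--Yau compactifications were constructed for punctured surfaces by Whang \cite{Whang} for $SL(2,\CC)$ and by Kim \cite{Kim} for $SL(3,\CC)$, and for the compact surface of genus one by Mauri--Mazzon--Stevenson \cite{MMS}. The results closest to ours are those of \cite{AB, Su} recalled above, and the dlt log Calabi--Yau compactifications of twisted character varieties of Huang--Su \cite[Theorem 1.2]{HS}. By Theorem \ref{thm_B}, the latter cannot be made snc for $GL(r,\CC)$. The idea of combining an extension of the Poisson bracket with a logarithmic bound on the Goldman volume form appears in \cite{Su}, and we claim no novelty for that bound, which we recover in Lemma \ref{lem_log}. The existence of an snc log Calabi--Yau compactification is a hypothesis in Harder's work on $P=W$ \cite{Harder}; see \cite[\S1.1]{MMS}.

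\subsubsection{Lattices and buildings}
Convex hulls of triples of lattices appear in Le's higher laminations \cite{Le1}. The mixed determinants of \S\ref{sec_filling} are those studied by Le--O'Dorney \cite{LO}. Lemma \ref{lem_rado} is a variant of the min-max formulas of \cite{LO, Le2}, and the use of a linear marriage theorem to prove it comes from \cite{Le2}. The last step in the proof of Theorem \ref{thm_C} is a familiar argument from work on the Lipman--Zariski problem; compare \cite{Bergner}.

\subsubsection{Remaining cases}
We do not settle Question \ref{question} for $d>1$ when $g=0$ or $G=SL(r,\CC)$. For $GL(r,\CC)$, $g=0$, and $N>2$, the only missing ingredient for a negative answer is the arc of Lemma \ref{lem_arc}, whose construction uses a handle. It would also be interesting to find the condition that replaces $d=1$ for other reductive groups.

\section{Self-dual lattices from buildings}
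\label{sec_lattices}

We recall a simplicial formula for the Goldman form in \S\ref{sec_goldman}. In \S\ref{sec_adapted}, we associate a lattice of tangent vectors to an equivariant simplicial map to the building. We construct such maps in \S\ref{sec_filling}. Throughout the paper, $\bC$ is generic and $\cX:=\Ch_{g,n}^{GL(r,\CC),\bC}$.

\subsection{The Goldman form}
\label{sec_goldman}

Fix a simplicial triangulation $\cT$ of $\bS_g$ whose vertices include the punctures. We declare the other vertices to be punctures with trivial local monodromy. This affects neither $(\cX,\omega)$, nor genericity, nor $d$. We order the vertices and orient each edge towards its larger endpoint.

Let $\Gamma=\pi_1(\bS_{g,n})$, and let $\widetilde\cT$ be the lift of $\cT$ to the universal cover, with the ideal vertices added. It is simply connected, and $\Gamma$ acts freely on its edges and triangles. The stabilizer of a vertex $u$ is generated by a loop $c_u$ around the corresponding puncture. For a subdivision $\cS$ of $\cT$, we define $\widetilde\cS$ in the same way, and set $c_w=1$ at the new vertices $w$.

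The space of representations is a principal $PGL(r,\CC)$-bundle over $\cX$. Hence the matrix algebra descends to an Azumaya algebra on $\cX$, whose class we denote by $\alpha\in\Br(\cX)$. Let $K\supset\CC$ be a field and let $x\in\cX(K)$. The fiber at $x$ is a central simple $K$-algebra $\cA$ of degree $r$, with reduced trace $\tr$. It comes with a homomorphism $\rho:\Gamma\to\cA^\star$ whose image spans $\cA$. We let $\Gamma$ act on $\cA$ by conjugation.

A tangent vector at $x$ is the class $[z]$ of a cocycle $z:\Gamma\to\cA$ whose restriction to each $\langle c_u\rangle$ is a coboundary. It corresponds to the deformation $\rho_\ep=(1+\ep z)\rho$, where $\ep^2=0$. A function $b$ from a $\Gamma$-set to $\cA$ is \emph{$z$-equivariant} if
\[ b(\gamma\sigma)=\gamma\cdot b(\sigma)+z(\gamma)\,.\]

Let $C^\bullet$ be the complex of $\Gamma$-equivariant $\cA$-valued cochains on $\widetilde\cS$. The trace pairing identifies its dual with the twisted chain complex $C_\bullet$. The $1$-cocycles are exactly the cochains $\delta b$, where $b$ is a $z$-equivariant function on the vertices, for some $z$ as above. This identifies $T_x\cX$ with $H^1(C^\bullet)$. Similarly, the $1$-cycles are exactly the chains $e\mapsto h(e_+)-h(e_-)$, where $h$ is a $z'$-equivariant function on the triangles, for some $z'$ as above. Here $e_\pm$ are the triangles to the left and right of the edge $e$. The Goldman form is the Poincar\'e duality pairing \cite{Goldman, GHJW}. Up to a universal sign, it is therefore given by
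\begin{equation}\label{eq_goldman}
\omega([z],[z'])=\sum_{e}\tr\big(\delta b(e)\,(h(e_+)-h(e_-))\big)\,,
\end{equation}
where $e$ runs over the edges of $\widetilde\cS$ modulo $\Gamma$.

The decomposition of $\cA$ into scalars and trace-free elements gives an orthogonal decomposition of $T_x\cX$. If the classes lie in $SL(r,\CC)$, then the $SL(r,\CC)$ character variety is closed in $\cX$, and its tangent space is the trace-free summand.

\subsection{Adapted systems of lattices}
\label{sec_adapted}

Assume now that $K$ has a discrete valuation, with valuation ring $O\supset\CC$, uniformizer $t$, and residue field $\kappa$. We assume that $\cA=\End_\DD(V)$ for a left vector space $V$ over a division algebra of the form
\begin{equation}\label{eq_D}
\DD=K\langle\mu,\Pi\rangle/(\mu^k=\nu,\ \Pi^k=t,\ \mu\Pi=\zeta\Pi\mu)\,.
\end{equation}
Here $\zeta$ is a primitive $k$-th root of unity, $\nu\in O^\star$, and $\kappa':=\kappa(\nu^{1/k})$ has degree $k$ over $\kappa$. The order $\fO=O[\mu,\Pi]$ is local, with maximal ideal $\Pi\fO=\fO\Pi$ and residue field $\kappa'$. The \emph{split case} is $k=1$, where $\DD=K$ and $\Pi=t$. It is the only case needed for Theorem \ref{thm_A}.

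A \emph{lattice} in $V$ is a finitely generated $\fO$-submodule $L$ that spans $V$. Its \emph{class} $[L]$ is the set of all lattices $\Pi^jL$.

\begin{definition}
An \emph{adapted system} on $\cS$ is a $\Gamma$-equivariant assignment of a class $[L_w]$ to each vertex $w$ of $\widetilde\cS$, such that the three classes at each triangle have representatives forming a chain $L\subset L'\subset L''\subset\Pi^{-1}L$. We write
\[
\fg_w:=\End_\fO(L_w)\subset\cA\,,\qquad \fg_w^+:=\Hom_\fO(L_w,\Pi L_w)\subset\fg_w\,.
\]
The \emph{tangent lattice} $\Lambda\subset T_x\cX$ consists of the classes $[z]$ for which there is a $z$-equivariant function $b$ on the vertices with
\begin{equation}\label{eq_b}
b(w)-b(w')\in\fg_w+\fg_{w'}\qquad\text{for every edge }ww'\,.
\end{equation}
\end{definition}

We will use two elementary facts. First, a chain as in the definition is a flag in $\Pi^{-1}L/L$. So each triangle has a \emph{diagonalizing basis} $(v_i)$ of $V$, in which its three lattices have the form $\bigoplus_i\Pi^{a_i}\fO v_i$. In this basis, $\fg_w$ consists of the matrices whose entries lie in prescribed fractional ideals $\Pi^{a_{ij}}\fO$, with $a_{ji}=-a_{ij}$. Raising each exponent by one gives $\fg_w^+$.

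Second, $c_w$ acts diagonalizably on $\cA$, with eigenvalues in $\CC$. Thus taking $c_w$-invariants is exact on stable $\CC$-subspaces and their quotients. Since $z$ is a coboundary on $\langle c_w\rangle$, it follows that
\begin{equation}\label{eq_cosets}
\text{a $z$-equivariant family of cosets of the $\fg_w$ lifts to a $z$-equivariant function.}
\end{equation}

\begin{proposition}\label{prop_selfdual}
For every adapted system, the following hold:
\begin{itemize}
\item[(i)] A class $[z]$ lies in $\Lambda$ if and only if there is a $z$-equivariant function $h$ on the triangles with
\begin{equation}\label{eq_h}
h(e_+)-h(e_-)\in\fg_w\cap\fg_{w'}\qquad\text{for every edge }e=ww'\,.
\end{equation}
\item[(ii)] In the split case, $\Lambda$ is self-dual, and so is its intersection with the trace-free summand.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $b$ satisfies \eqref{eq_b}, and consider a triangle $\Delta$. The three cosets $b(w)+\fg_w$ at its vertices meet pairwise. In a diagonalizing basis, they are products of balls in $\DD$. Two ultrametric balls that meet are nested, so the three cosets have a common point $h(\Delta)$. We can choose these points $z$-equivariantly because $\Gamma$ acts freely on triangles. Then \eqref{eq_h} holds.

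Conversely, suppose that $h$ satisfies \eqref{eq_h}. The link of a vertex $w$ is connected, so the values of $h$ on the triangles containing $w$ lie in a single coset of $\fg_w$. By \eqref{eq_cosets}, we can choose $b(w)$ in this coset $z$-equivariantly. Then \eqref{eq_b} holds. This proves (i).

In the split case, let $C^1_O\subset C^1$ be the lattice of cochains whose value on each edge $ww'$ lies in $\fg_w+\fg_{w'}$. Each $\fg_w$ is its own dual for the trace pairing. Hence the dual of $C^1_O$ consists of the chains with coefficients in $\fg_w\cap\fg_{w'}$. By (i) and \eqref{eq_goldman}, we get $\omega(\Lambda,\Lambda)\subset O$.

Now suppose that $\omega(\Lambda,\xi)\subset O$. The cocycles in $C^1_O$ form a direct summand of $C_O^1$, on which $\omega(-,\xi)$ takes values in $O$. Extend this functional to an $O$-linear map $C^1_O\to O$. We obtain a chain with coefficients in $\fg_w\cap\fg_{w'}$ that annihilates the coboundaries, so it is a cycle. By \eqref{eq_goldman} and nondegeneracy, this cycle represents $\xi$. Thus $\xi\in\Lambda$ by (i).

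Finally, the projection $\frac1r\tr$ onto the scalars preserves every $\fg_w$. So $\Lambda$ is the orthogonal sum of its scalar and trace-free parts, and both are self-dual.
\end{proof}

A $\CC$-derivation $\partial$ of $K$ defines a tangent vector $\partial x\in T_x\cX$. We call $\partial$ \emph{logarithmic} if $\partial O\subset O$ and $\partial t\in tO$.

\begin{lemma}\label{lem_KS}
If $\partial$ is logarithmic, then $\partial x$ lies in the tangent lattice of every adapted system.
\end{lemma}

\begin{proof}
Extend $\partial$ to $\DD$ by $\partial\mu=\frac{\partial\nu}{k\nu}\mu$ and $\partial\Pi=\frac{\partial t}{kt}\Pi$. It preserves every $\Pi^j\fO$. A connection is an additive map $\nabla:V\to V$ such that $\nabla(fv)=\partial(f)v+f\nabla v$ for $f\in\DD$. Fix a connection $\nabla_0$. Then $[\nabla_0,-]$ is a derivation of $\cA$ extending $\partial$, so $\partial x$ is represented by
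\[ z(\gamma)=[\nabla_0,\rho(\gamma)]\rho(\gamma)^{-1}=\nabla_0-\rho(\gamma)\nabla_0\rho(\gamma)^{-1}\,.\]
Choose diagonalizing bases equivariantly, and let $\nabla_\Delta$ be the connection that annihilates the basis of the triangle $\Delta$. It preserves the lattices at the three vertices of $\Delta$. Hence $h(\Delta)=\nabla_0-\nabla_\Delta$ is $z$-equivariant and satisfies \eqref{eq_h}.
\end{proof}

\subsection{Filling triangles}
\label{sec_filling}

A \emph{nested system} is an equivariant family of lattices $L_u$, indexed by the vertices of $\widetilde\cT$, such that $L_u\subset L_{u'}$ for every edge $u\to u'$. Nested systems exist: choose a $c_u$-stable lattice for one vertex $u$ in each orbit, and rescale these lattices following the order of the vertices.

Given a nested system, choose $\ell\geq1$ at least as large as the length of $L_{u'}/L_u$ for every edge. Let $\cS$ be the standard subdivision of each triangle of $\cT$ into $\ell^2$ triangles. In a triangle $u_1\to u_2\to u_3$ of $\widetilde\cT$, we label the vertices of $\widetilde\cS$ by the integer vectors
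\begin{equation}\label{eq_triangle}
\ba=(a_1,a_2,a_3)\,,\qquad \ell\geq a_1\geq a_2\geq a_3=0\,,
\end{equation}
with $u_1=(\ell,0,0)$, $u_2=(\ell,\ell,0)$, and $u_3=(0,0,0)$. The edges join $\ba$ to $\ba'$, where $\ba'-\ba$ is $(1,0,0)$, $(0,1,0)$, or $(1,1,0)$. Write $L_j:=L_{u_j}$ for the lattices of the nested system, and set
\begin{equation}\label{eq_fill}
L_\ba:=\Pi^{-a_1}L_1+\Pi^{-a_2}L_2+\Pi^{-a_3}L_3\,.
\end{equation}
An \emph{elementary inclusion} is an inclusion between representatives of the classes at the two ends of an edge of $\widetilde\cS$.

\begin{lemma}\label{lem_fill}
The following hold:
\begin{itemize}
\item[(i)] The classes $[L_\ba]$ define an adapted system on $\cS$ extending the classes $[L_u]$.
\item[(ii)] Each inclusion $\Pi^{-a_j}L_j\subset L_\ba$ is a composition of elementary inclusions along a path from $u_j$ to $\ba$. The same holds for the inclusions $L_u\subset L_{u'}$.
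\end{itemize}
\end{lemma}

\begin{proof}
We have $L_1\subset L_2\subset L_3\subset\Pi^{-\ell}L_1$. On the sides $a_2=0$, $a_1=a_2$, and $a_1=\ell$, the lattice $L_\ba$ is therefore equal to
\[
\Pi^{-a_1}L_1+L_3\,,\qquad \Pi^{-a_2}L_2+L_3\,,\qquad \Pi^{-a_2}\big(\Pi^{-(\ell-a_2)}L_1+L_2\big)\,,
\]
respectively. So on each edge $u\to u'$, the point $c$ steps away from $u'$ carries the class of $\Pi^{-c}L_u+L_{u'}$. This does not depend on the adjacent triangle, and it gives the original classes at the endpoints. Each small triangle has vertices $\ba\leq\ba'\leq\ba+(1,1,0)$, which give the required chain. This proves (i).

For (ii), each of the following inclusions factors along a straight segment of the subdivision:
\begin{align*}
\Pi^{-a_1}L_1=\Pi^{\ell-a_1}L_{(\ell,0,0)}&\subset L_{(a_1,0,0)}\subset L_\ba\,,\\
\Pi^{-a_2}L_2=\Pi^{\ell-a_2}L_{(\ell,\ell,0)}&\subset L_{(a_2,a_2,0)}\subset L_\ba\,,\\
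L_3=L_{(0,0,0)}&\subset L_{(a_1,0,0)}\subset L_\ba\,.
\end{align*}
The last assertion follows by taking $\ba=u_2$ and $\ba=u_3$.
\end{proof}

We call this adapted system the \emph{filling} of the nested system.

Assume now that we are in the split case. For $\bi=(i_1,i_2,i_3)\in\ZZ_{\geq0}^3$ with $i_1+i_2+i_3=r$, the \emph{mixed determinant} $J_\bi\subset\det V$ is the $O$-span of the products $v_1\wedge\dots\wedge v_r$ with $i_j$ factors taken from $L_j$.

\begin{lemma}\label{lem_rado}
For every $\bi$, there is a vertex $\ba$ as in \eqref{eq_triangle} such that $J_\bi=t^{\bi\cdot\ba}\det L_\ba$.
\end{lemma}

\begin{proof}
Define $L_\ba$ by \eqref{eq_fill} for every $\ba\in\ZZ^3$. Then $0\neq J_\bi\subset t^{\bi\cdot\ba}\det L_\ba$. Let $\psi(\ba)\geq 0$ be the colength, and choose $\ba$ minimizing $\psi$. Increase each $a_j$ as far as possible without changing $L_\ba$. This does not increase $\psi$, and afterwards $a_1\geq a_2\geq a_3\geq a_1-\ell$. Since $\psi$ is invariant under translation by $(1,1,1)$, we may assume that \eqref{eq_triangle} holds.

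Let $U_j$ be the image of $t^{-a_j}L_j$ in $L_\ba/tL_\ba$. For $S\subset\{1,2,3\}$ with indicator vector $1_S$, the length of $L_{\ba+1_S}/L_\ba$ is $\dim\sum_{j\in S}U_j$. Hence
\[
0\leq\psi(\ba+1_S)-\psi(\ba)=\dim\sum_{j\in S}U_j-\sum_{j\in S}i_j\,.
\]
Rado's theorem \cite{Rado} states that finitely many subspaces admit linearly independent representatives if, for every $c$, any $c$ of them span a space of dimension at least $c$. We apply it to the $U_j$, each repeated $i_j$ times. We obtain a basis of $L_\ba/tL_\ba$ with $i_j$ vectors in $U_j$, so $\psi(\ba)=0$.
\end{proof}

\section{Normal crossing compactifications from quiver moduli}
\label{sec_compact}

We construct a projective compactification $Z_\cT$ in \S\ref{sec_quiver}, state the general criterion in \S\ref{sec_statement}, and verify its hypothesis for $Z_\cT$ in \S\ref{sec_application}.

\subsection{Diagrams and their moduli}
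\label{sec_quiver}

\begin{definition}
A \emph{diagram} over a $\CC$-scheme is a $\Gamma$-equivariant family of vector bundles $\cE_u$ and maps $\varphi_{uu'}:\cE_u\to\cE_{u'}$, indexed by the vertices $u$ and the edges $u\to u'$ of $\widetilde\cT$. We require $\cE_u$ to be the direct sum of the eigenbundles $\cE_{u,\lambda}$ of $c_u$, where $\lambda$ runs over the eigenvalues prescribed at $u$.
\end{definition}

After choosing orbit representatives, diagrams are the representations of a finite quiver without oriented cycles. Its vertices are the pairs $(u,\lambda)$ with $u$ a vertex of $\cT$. It has one arrow $(u,\lambda)\to(u',\lambda')$ whenever $u\to u'$ is an edge. For a dimension vector $\mathbf k$, set
\[
\theta_0(\mathbf k):=\sum_{u\to u'}\Big(\sum_{\lambda'}k_{u',\lambda'}-\sum_\lambda k_{u,\lambda}\Big)\,,
\]
where the outer sum is over the edges of $\cT$. Let $\bfm=(m_{u,\lambda})$. Choose an integral linear form $\theta_1$ that vanishes on $\bfm$, but on no integral vector $0\leq\mathbf k\leq\bfm$ that is not proportional to $\bfm$. Set $\theta:=c\,\theta_0+\theta_1$, where the integer $c$ exceeds $|\theta_1(\mathbf k)|$ for all $0\leq\mathbf k\leq\bfm$. A diagram over a field, with dimension vector proportional to $\bfm$, is \emph{stable} if $\theta$ is positive on all its nonzero proper subdiagrams.

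For the rest of \S\ref{sec_compact}, assume that $d=1$. Then $\bfm$ is indivisible, and semistability is equivalent to stability. By King \cite[Propositions 4.3 and 5.3]{King}, the stable diagrams of dimension vector $\bfm$ have a projective fine moduli space $\cM$. That is, $\cM$ carries a universal diagram, and every family of stable diagrams is pulled back from it by a unique morphism, up to a twist by a line bundle.

\begin{lemma}\label{lem_embedding}
The variety $\cX$ is the locally closed subscheme of $\cM$ on which all the maps $\varphi_{uu'}$ are invertible and $\varphi_{u_1u_3}=\varphi_{u_2u_3}\varphi_{u_1u_2}$ for every triangle.
\end{lemma}

\begin{proof}
Since $\widetilde\cT$ is simply connected, such maps identify all the $\cE_u$ with a single bundle $V$. So over any base, these diagrams are the same as representations of $\Gamma$ with the prescribed local monodromies. It remains to check that they are stable. The maps in a subdiagram are injective, so $\theta_0\geq0$ on it. Equality holds only if the subdiagram is a single $\Gamma$-invariant subspace of $V$. By irreducibility, $\theta_0\geq1$, and hence $\theta>0$, on every nonzero proper subdiagram.
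\end{proof}

Let $X\subset\cX$ be a connected component of the $GL(r,\CC)$ or $SL(r,\CC)$ character variety, and let $\overline X$ be its closure in $\cM$. For a triangle $\Delta=(u_1\to u_2\to u_3)$ and $\bi$ as in \S\ref{sec_filling}, consider the map
\[
(\varphi_{u_1u_3},\ \varphi_{u_2u_3},\ \mathrm{id}):\cE_{u_1}\oplus\cE_{u_2}\oplus\cE_{u_3}\longrightarrow\cE_{u_3}\,.
\]
Let $\cJ_{\Delta,\bi}\subset\cO_{\overline X}$ be the ideal generated by its maximal minors with $i_j$ columns in the $j$-th block. This ideal depends only on the $\Gamma$-orbit of $\Delta$, and it is trivial on $X$. The ideal $\cJ_{\Delta,(r,0,0)}$ is generated by $\det\varphi_{u_1u_3}=\det\varphi_{u_2u_3}\det\varphi_{u_1u_2}$. So by Lemma \ref{lem_embedding}, the union of the zero loci of the $\cJ_{\Delta,\bi}$ is exactly $\overline X\setminus X$.

\begin{definition}
Let $Z_\cT$ be the blow-up of $\overline X$ along the product of the finitely many ideals $\cJ_{\Delta,\bi}$. These ideals define effective Cartier divisors $B_{\Delta,\bi}$ on $Z_\cT$, whose complement is $X$.
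\end{definition}

\begin{example}
For $r=2$, the ideals with $\bi=(1,0,1)$, $(0,1,1)$, and $(1,1,0)$ are generated by the entries of $\varphi_{u_1u_3}$, $\varphi_{u_2u_3}$, and $\det(\varphi_{u_2u_3})\varphi_{u_1u_2}$. The other ideals are already invertible. Thus $Z_\cT$ is obtained by blowing up the subschemes on which one of the maps vanishes.
\end{example}

\subsection{Statement of the normal crossing criterion}
\label{sec_statement}

Let $Z$ be an integral projective variety, and let $X$ be the complement of effective Cartier divisors $B_1,\dots,B_s$. Let $v$ be a divisorial valuation of $\CC(X)$ with center $p\in Z\setminus X$. Recall that $\Theta_v$ consists of the derivations $\partial$ such that
\begin{equation}\label{eq_Theta}
\partial(\cO_{Z,p})\subset O_v\qquad\text{and}\qquad \partial f_j\in f_jO_v\quad\text{for all }j\,,
\end{equation}
where $f_j$ is a local equation of $B_j$. The following result is Theorem \ref{thm_C}. We prove it in \S\ref{sec_criterion}.

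\begin{theorem}\label{thm_main_C}
Assume that $X$ is smooth, with a symplectic form $\omega$ for which every $\Theta_v$ is self-dual. Let $(Y,D)$ be the functorial log resolution of the normalization of $Z$, with its reduced boundary. Then $\omega$ is an everywhere nondegenerate section of $\Omega_Y^2(\log D)$, and $K_Y+D\sim0$.
\end{theorem}

\subsection{Normal crossing compactifications of character varieties}
\label{sec_application}

Let $v$ be a divisorial valuation of $K=\CC(X)$, with valuation ring $O$ and center $p\in Z_\cT\setminus X$. Let $x\in X(K)$ be the generic point, so that $\Der_\CC(K)=T_xX$. The universal diagram pulls back to a nested system $(L_u)$ of $O$-lattices in the representation $V$ at $x$. In particular, we are in the split case. Let $\Lambda\subset T_x\cX$ be the tangent lattice of the filling of $(L_u)$.

\begin{proposition}\label{prop_key}
For $Z_\cT$ and the divisors $B_{\Delta,\bi}$, we have $\Theta_v=\Lambda\cap T_xX$.
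\end{proposition}

\begin{proof}
Let $\partial\in T_xX$ be represented by a cocycle $z$, and let $x_\ep\in X(K[\ep])$ be the corresponding point. Then \eqref{eq_Theta} is equivalent to the following condition:
\begin{itemize}
\item[($\ast$)] $x_\ep$ extends to an $O[\ep]$-point of $Z_\cT$, along which each $\cJ_{\Delta,\bi}$ pulls back to the ideal generated by a power of $t$.
\end{itemize}
Indeed, $x_\ep$ is given by $f\mapsto f+\ep\,\partial f$, and $f+\ep\,\partial f$ is $f$ times a unit of $O[\ep]$ exactly when $\partial f\in fO$.

A \emph{lift} of a lattice $L$ is a submodule of $V[\ep]$ of the form $(1+\ep b)L[\ep]$, with $b\in\cA$. Equivalently, it is the $O[\ep]$-span of a basis of $V[\ep]$ that reduces to a basis of $L$. The lift determines $b$ modulo $\End(L)$. An inclusion $L\subset L'$ holds for the lifts given by $b$ and $b'$ if and only if $b-b'\in\Hom(L,L')$. This module always contains $\End(L)+\End(L')$. Moreover, if $L\subset L'\subset t^{-1}L$, then
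\begin{equation}\label{eq_hom}
\Hom(L,L')\cap\Hom(L',t^{-1}L)=\End(L)+\End(L')\,.
\end{equation}
To see this, write $L'=P\oplus Q$ and $L=P\oplus tQ$. Both sides are equal to
\[ \End(P)\oplus\End(Q)\oplus\Hom(P,Q)\oplus t^{-1}\Hom(Q,P)\,.\]

Suppose first that ($\ast$) holds. The universal diagram pulls back to a nested family of lifts $L_u^\ep$, equivariant for $\rho_\ep$. In a triangle, each mixed determinant $J_\bi^\ep$ of these lifts is a power of $t$ times $\det L_3^\ep$. Taking $\bi=(r,0,0)$ and using Cramer's rule, we get
\begin{equation}\label{eq_eps_chain}
L_1^\ep\subset L_2^\ep\subset L_3^\ep\subset t^{-\ell}L_1^\ep\,.
\end{equation}
Set $L_\ba^\ep:=\sum_jt^{-a_j}L_j^\ep$. The exterior products of $r$ of its elements span $\sum_\bi t^{-\bi\cdot\ba}J_\bi^\ep$, which is again a power of $t$ times $\det L_3^\ep$. Since $O[\ep]$ is local, a single exterior product generates this module. By Cramer's rule, its factors form a basis of $L_\ba^\ep$. Thus $L_\ba^\ep$ is a lift of $L_\ba$.

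By \eqref{eq_eps_chain}, the computation in Lemma \ref{lem_fill}(i) applies to these lifts. So they agree along the sides of adjacent triangles, up to powers of $t$. They define a $z$-equivariant family of cosets of the $\fg_w$, and hence by \eqref{eq_cosets} a $z$-equivariant function $b$. For each edge from $\ba$ to $\ba'\geq\ba$, we have $L_\ba^\ep\subset L_{\ba'}^\ep\subset t^{-1}L_\ba^\ep$. By \eqref{eq_hom}, the function $b$ satisfies \eqref{eq_b}. Therefore $\partial\in\Lambda$.

Conversely, suppose that a $z$-equivariant function $b$ satisfies \eqref{eq_b}. At each vertex $w$, lift all the lattices of the class $[L_w]$ using $b(w)$. Every elementary inclusion holds for the lifts. By Lemma \ref{lem_fill}(ii), it follows that
\[
L_u^\ep\subset L_{u'}^\ep\qquad\text{and}\qquad t^{-a_j}L_j^\ep\subset L_\ba^\ep\,.
\]
The first inclusions define a diagram over $O[\ep]$. It is stable because its reduction modulo $\ep$ is stable. We obtain an $O[\ep]$-point of $\cM$ extending $x_\ep$. It factors through $\overline X$ because $O[\ep]\subset K[\ep]$.

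Given $\bi$, choose $\ba$ as in Lemma \ref{lem_rado}. The second inclusions give $J_\bi^\ep\subset t^{\bi\cdot\ba}\det L_\ba^\ep$. This inclusion is surjective modulo $\ep$, so it is an equality. By \eqref{eq_b}, the function $\tr b$ is constant modulo $O$. Hence $\det L_\ba^\ep$ is a power of $t$ times $\det L_3^\ep$. Thus each $\cJ_{\Delta,\bi}$ pulls back to the ideal generated by a power of $t$. By the universal property of the blow-up, our point lifts to $Z_\cT$, and ($\ast$) holds.
\end{proof}

The following result is Theorem \ref{thm_A}.

\begin{theorem}\label{thm_main_A}
Let $G$ be $GL(r,\CC)$ or $SL(r,\CC)$, let $\bC$ be generic with $d=1$, and let $X$ be a connected component of $\Ch_{g,n}^{G,\bC}$. Then the functorial log resolution of the normalization of $Z_\cT$ is an snc log Calabi--Yau compactification of $X$, on which $\omega$ is a nondegenerate logarithmic form.
\end{theorem}

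\begin{proof}
Every $\Theta_v$ is self-dual by Propositions \ref{prop_key} and \ref{prop_selfdual}(ii), so Theorem \ref{thm_main_C} applies.
\end{proof}

\section{The Brauer obstruction}
\label{sec_obstruction}

We study the ramification of $\alpha$ in \S\ref{sec_ramification}. In \S\ref{sec_degenerate}, we show that maximal ramification along a divisor forces $\omega$ to degenerate. We prove Theorem \ref{thm_B} in \S\ref{sec_end_B}. For a divisorial valuation $v$ on a component of $\cX$, we write $T_v$ for the lattice of logarithmic derivations of the function field. It is the stalk of the logarithmic tangent sheaf at the generic point of the divisor.

\subsection{Ramification of the universal Brauer class}
\label{sec_ramification}

The spectral projectors of the local monodromies are idempotents of $\cA$ of reduced ranks $m_{i,\lambda}$. Hence the index of $\alpha$ at every field-valued point divides $d$. So does the order of its residue at any discrete valuation. We refer to \cite{CTS} for residues and purity.

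\begin{lemma}\label{lem_arc}
Let $g\geq1$ and $K_0=\CC(\nu)(\!(t)\!)$. There is a point $x_0\in\cX(K_0)$ such that the residue of $x_0^\star\alpha$ has order $d$.
\end{lemma}

\begin{proof}
Let $s=r/d$, and let $M_i\in GL(s,\CC)$ be a diagonal matrix in which each $\lambda$ occurs $m_{i,\lambda}/d$ times. Write $(M_1\cdots M_n)^{-1}=\mathrm{diag}(p_1,\dots,p_s)$. By genericity, $\zeta:=p_1\cdots p_s$ is a primitive $d$-th root of unity. Let $\DD$ be the algebra \eqref{eq_D} over $K_0$, with $k=d$ and this $\zeta$. In $GL(s,\DD)$, set
\[
A:=\mu\,\mathrm{diag}(p_1,\ p_1p_2,\ \dots,\ p_1\cdots p_s)\,.
\]
Let $B$ be the matrix whose only nonzero entries are $B_{1,s}=\Pi$ and $B_{j,j-1}=1$ for $2\leq j\leq s$. Since $\mu\Pi\mu^{-1}\Pi^{-1}=\zeta$, we have $ABA^{-1}B^{-1}=\mathrm{diag}(p_1,\dots,p_s)$. Taking the other handle matrices to be trivial gives a homomorphism $\Gamma\to GL(s,\DD)$.

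Over a splitting field of $\DD$, its local monodromies lie in the classes $C_i$. It is therefore absolutely irreducible, and it defines a point $x_0\in\cX(K_0)$ whose algebra is $\mathrm{Mat}_s(\DD)$. The residue of this algebra corresponds to the cyclic extension $\CC(\nu^{1/d})/\CC(\nu)$, so it has order $d$.
\end{proof}

\subsection{Degeneration of the Goldman form}
\label{sec_degenerate}

\begin{lemma}\label{lem_log}
For every divisorial valuation $v$, we have $\omega(T_v,T_v)\subset O_v$.
\end{lemma}

\begin{proof}
Extend $v$ to a finite extension of the function field that splits $\cA$. Logarithmic derivations extend to logarithmic derivations, because the residue characteristic is zero. An adapted system exists by Lemma \ref{lem_fill}. The claim follows from Lemma \ref{lem_KS} and Proposition \ref{prop_selfdual}(ii).
\end{proof}

\begin{proposition}\label{prop_degenerate}
Assume that $d\geq2$ and $N>2$. If the residue of $\alpha$ at $v$ has order $d$, then $\omega$ is degenerate on $T_v/tT_v$.
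\end{proposition}

\begin{proof}
Let $K$ be the completion of the function field at $v$. The residue of $\alpha$ corresponds to an extension $\kappa'=\kappa(\nu^{1/d})$ of degree $d$, with $\nu\in O^\star$. By Witt's decomposition and the index formula \cite[\S5]{JW}, we have $\alpha=\alpha_0+(\nu,t)$ in $\Br(K)$, where $\alpha_0\in\Br(\kappa)$ and $(\nu,t)$ is a symbol of degree $d$, and
\[
\mathrm{ind}(\alpha)=d\cdot\mathrm{ind}(\alpha_0\otimes\kappa')\,.
\]
Since $\mathrm{ind}(\alpha)$ divides $d$, the field $\kappa'$ splits $\alpha_0$. Hence $\alpha_0=(\nu,\nu')$ for some unit $\nu'$. After replacing $t$ by $\nu't$, we are in the situation of \S\ref{sec_adapted} with $k=d$.

\medskip
\emph{Step 1: a nested system with stable reduction.} We use a form of Langton's argument \cite{Langton}. Fix a nested system $L^0$. For any nested system $L$, let $\iota(L)$ be the vector of the relative lengths $[L_{u,\lambda}:L^0_{u,\lambda}]\in\ZZ$ of the eigenlattices. Up to a constant, $\theta_0(\iota(L))$ is the sum of the lengths of $L_{u'}/L_u$ over the edges of $\cT$. So it attains a minimum.

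We claim that $\theta_1(\iota(L))$ is bounded on the set of minimizers. Fix a vertex $u$. On that set the lengths along the edges are bounded. Hence, for each $\gamma\in\Gamma$, there is a constant $c_\gamma$ with $\rho(\gamma)L_u\subset\Pi^{-c_\gamma}L_u$. Since $\rho(\Gamma)$ spans $\cA$, there is a constant $c$ with
\[
L_u\subset\End_\fO(L_u^0)\,L_u\subset\Pi^{-c}L_u\,.
\]
The middle lattice is $\Pi^jL_u^0$ for some $j$. Therefore $\iota(L)$ is bounded modulo $\ZZ\cdot\bfm/d$, which proves the claim.

Choose $L$ that minimizes $(\theta_0,\theta_1)(\iota(L))$ lexicographically. Let $F=(L_u/\Pi L_u)$, which is a diagram over $\kappa'$ with dimension vector $\bfm/d$. A nonzero proper subdiagram $F'$ lifts to a nested system $L'$ between $\Pi L$ and $L$, and $\iota(L')-\iota(\Pi L)=\dim F'$. Thus $(\theta_0,\theta_1)(\dim F')\geq0$ lexicographically. Since $\bfm/d$ is indivisible, $\theta_1(\dim F')\neq0$. So $F$ is stable, and $\End(F)$ is a division algebra over $\kappa'$. Its dimension divides every $m_{u,\lambda}/d$, whence
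\begin{equation}\label{eq_End}
\End(F)=\kappa'\,.
\end{equation}

\medskip
\emph{Step 2: the residual complex.} Consider the filling of $L$. Let $C_O^\bullet$ be the subcomplex of $C^\bullet$ whose values on each cell $\sigma$ lie in $\sum_{w\in\sigma}\fg_w$. Define $C_+^\bullet$ in the same way using $\sum_{w\in\sigma}\fg_w^+$. The quotient $\overline C^\bullet:=C_O^\bullet/C_+^\bullet$ is a complex of $\kappa$-vector spaces.

A diagonalizing basis shows that a cell with trivial stabilizer contributes $d(r/d)^2=r^2/d$ to the dimension of $\overline C^\bullet$. A puncture $u$ contributes $\sum_\lambda m_{u,\lambda}^2/d$. By \eqref{eq_dim},
\begin{equation}\label{eq_euler}
\chi(\overline C^\bullet)=(2-N)/d\,.
\end{equation}

An element of $H^0(\overline C^\bullet)$ is an equivariant family $\beta_w\in\fg_w/\fg_w^+$, with $\beta_w-\beta_{w'}\in\fg_w^++\fg_{w'}^+$ along each edge. Each $\fg_w/\fg_w^+$ acts faithfully on $P/\Pi P$ for every $P\in[L_w]$. For an elementary inclusion $P\subset P'$, we have $(\fg_w^++\fg_{w'}^+)P\subset\Pi P'$. Thus $\beta$ commutes with the induced map $P/\Pi P\to P'/\Pi P'$. By Lemma \ref{lem_fill}(ii), $\beta$ restricts to an endomorphism of $F$. By the same lemma and \eqref{eq_fill}, this restriction determines $\beta$. So $\dim_\kappa H^0(\overline C^\bullet)\leq d$ by \eqref{eq_End}.

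Next, let $\sigma$ be an edge or a triangle. The reduced trace modulo $t$ gives a perfect pairing between
\[
\sum_{w\in\sigma}\fg_w\Big/\sum_{w\in\sigma}\fg_w^+\qquad\text{and}\qquad\bigcap_{w\in\sigma}\fg_w\Big/\bigcap_{w\in\sigma}\fg_w^+\,.
\]
Indeed, in a diagonalizing basis, it pairs the $(i,j)$ entry with the $(j,i)$ entry through the trace form of $\kappa'/\kappa$. Hence the dual of $H^2(\overline C^\bullet)$ consists of the equivariant families of elements $h(\Delta)$ of the second quotient, such that $h(e_+)-h(e_-)\in\fg_w^+\cap\fg_{w'}^+$ for every edge $e=ww'$. Setting $\beta_w=h(\Delta)$, for any triangle $\Delta$ containing $w$, embeds this space in $H^0(\overline C^\bullet)$. So $\dim_\kappa H^2(\overline C^\bullet)\leq d$. With \eqref{eq_euler}, we obtain
\begin{equation}\label{eq_H1}
\dim_\kappa H^1(\overline C^\bullet)\leq(N-2)/d+2d\,.
\end{equation}

\medskip
\emph{Step 3: a null vector.} By \eqref{eq_dim}, we have $N=2+d^2q$, where
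\[ q=(2g-2+n)(r/d)^2-\sum_{i,\lambda}(m_{i,\lambda}/d)^2\,.\]
The integer $q$ is even, because $\sum_\lambda m_{i,\lambda}/d=r/d$ for every $i$. Since $N>2$, we have $q\geq2$. Therefore
\[
N-\big((N-2)/d+2d\big)=(d-1)(dq-2)>0\,.
\]
By Lemma \ref{lem_KS}, the $N$ vectors of a basis of $T_v$ are represented by cocycles in $C^1_O$. By \eqref{eq_H1}, their classes in $H^1(\overline C^\bullet)$ are linearly dependent. Hence some $\xi\in T_v\setminus tT_v$ is represented by a cocycle in $C^1_+$. Every $\xi'\in T_v$ is represented by a function $h$ satisfying \eqref{eq_h}. Since $\fg_w^+$ is an ideal of $\fg_w$ and $\tr(\fg_w^+)\subset tO$, formula \eqref{eq_goldman} gives $\omega(\xi,\xi')\in tO$.
\end{proof}

\subsection{End of the proof of the classification}
\label{sec_end_B}

The following result is Theorem \ref{thm_B}.

\begin{theorem}\label{thm_main_B}
Let $g\geq1$. Then $\cX$ has an snc log Calabi--Yau compactification if and only if either $d=1$, or $g=1$ and all the classes are scalar.
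\end{theorem}

\begin{proof}
The case $d=1$ is Theorem \ref{thm_main_A}. If $g=1$ and all the classes are scalar, then $\cX\simeq(\CC^\star)^2$ by \cite[\S2.2]{HRV}, and $\mathbb P^2$ with its coordinate triangle is a compactification as required. In all other cases, $d\geq2$, and $N>2$ by \eqref{eq_dim}.

Let $x_0$ be as in Lemma \ref{lem_arc}. Suppose that the component containing $x_0$ has an snc log Calabi--Yau compactification $(Y,D)$. Then $x_0$ extends to an arc $\Spec\CC(\nu)[[t]]\to Y$. Its closed point lies on $D$, because $x_0^\star\alpha$ is ramified. If that point lies on several components of $D$, blow up their intersection. The result is again an snc log Calabi--Yau compactification, and the total order of contact of the arc with the reduced boundary has decreased. We may therefore assume that the closed point lies on exactly one component $E$.

Let $c$ be the order of the residue of $\alpha$ along $E$, so that $c$ divides $d$. By purity, a Brauer class on a smooth variety extends across a divisor along which its residue vanishes. So $c\alpha$ extends to the complement of $D-E$ in $Y$. This open set contains the arc. Hence $c\,x_0^\star\alpha$ is unramified, and $c=d$.

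By Lemma \ref{lem_log}, $\omega^{N/2}$ is a nonzero global section of $\cO_Y(K_Y+D)$. By Proposition \ref{prop_degenerate}, it vanishes along $E$. This contradicts $K_Y+D\sim0$.
\end{proof}

\section{Proof of the normal crossing criterion}
\label{sec_criterion}

In this section, we prove Theorem \ref{thm_main_C}. Let $Z'$ be the normalization of $Z$, and let $D'=Z'\setminus X$ be its reduced boundary divisor. As in \S\ref{sec_obstruction}, we write $T_v$ for the lattice of logarithmic derivations at $v$. It is immediate from \eqref{eq_Theta} that
\begin{equation}\label{eq_inclusion}
T_v\subset\Theta_v\,.
\end{equation}
We prove equality for the components of $D'$ in \S\ref{sec_normalization}, and for the components of $D$ in \S\ref{sec_end_C}.

\subsection{Hamiltonian vector fields on the normalization}
\label{sec_normalization}

\begin{lemma}\label{lem_normalization}
If $v$ is the valuation of a component $E$ of $D'$, then $T_v=\Theta_v$.
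\end{lemma}

\begin{proof}
Since $Z'\to Z$ is finite, there are elements $g_i\in\cO_{Z,p}$ that restrict to a transcendence basis of $\CC(E)$. Choose $j$ with $v(f_j)>0$. The $dg_i$ restrict to a basis of $\Omega^1_{\CC(E)/\CC}$, and $df_j/f_j$ has nonzero residue along $E$. By the residue sequence, these forms are a basis of $\Omega^1_{Z'}(\log E)$ at the generic point of $E$. Every element of $\Theta_v$ pairs integrally with this basis, so it lies in $T_v$.
\end{proof}

Let $U\subset Z$ be an affine open set on which each $B_j$ has an equation $f_j$, and let $U'\subset Z'$ be its preimage. Consider the forms $dg$, for $g\in\cO(U)$, and the forms $df_j/f_j$. Let $\mathcal H_U$ be the set of vector fields on $U\cap X$ that correspond to these forms under $\omega$.

\begin{lemma}\label{lem_hamiltonian}
The following hold:
\begin{itemize}
\item[(i)] If $v$ has its center in $U\setminus X$, then $\mathcal H_U$ spans $\Theta_v$ over $O_v$.
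\item[(ii)] Every element of $\mathcal H_U$ is a derivation of $\cO_{U'}$ preserving the ideal of $D'$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq_Theta}, the forms above span the lattice dual to $\Theta_v$. Since $\Theta_v$ is self-dual, $\omega$ identifies this lattice with $\Theta_v$. This proves (i). By (i) and Lemma \ref{lem_normalization}, the elements of $\mathcal H_U$ are regular and tangent to $D'$ at all codimension one points of $U'$. Since $U'$ is normal and $D'$ is reduced, (ii) follows.
\end{proof}

\subsection{End of the proof of the normal crossing criterion}
\label{sec_end_C}

We use functorial log resolution in the following form; see \cite[Chapter 3]{Kollar} and \cite[\S4]{GKK}. There is a projective birational morphism $Y\to Z'$, which is an isomorphism over $X$, such that $Y$ is smooth and $D=Y\setminus X$ is a simple normal crossing divisor. Its formation commutes with local analytic isomorphisms of the pair $(Z',D')$. Consequently, as observed in \cite[\S4]{GKK}, a vector field on an open subset of $Z'$ that preserves $D'$ lifts to a section of $T_Y(-\log D)$, because its local flow lifts.

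Let $v$ be the valuation of a component of $D$, and choose $U$ containing its center. By Lemma \ref{lem_hamiltonian}(ii) and the lifting property, $\mathcal H_U\subset T_v$. By Lemma \ref{lem_hamiltonian}(i) and \eqref{eq_inclusion}, we get $T_v=\Theta_v$. Thus $T_v$ is self-dual. In other words, $\omega$ is logarithmic and nondegenerate at the generic point of every component of $D$.

It follows that $\omega$ is a global section of the vector bundle $\Omega_Y^2(\log D)$. Its top exterior power is a section of $\cO_Y(K_Y+D)$ that vanishes along no divisor, and hence vanishes nowhere. So $\omega$ is everywhere nondegenerate and $K_Y+D\sim0$. This proves Theorem \ref{thm_main_C}. \qed

\end{document}
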